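\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,amsmath}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}\newcommand{\HH}{\mathbf H}
\newcommand{\K}{\mathbf K}\newcommand{\LL}{\mathbf L}
\newcommand{\N}{\mathbf N}\newcommand{\Z}{\mathbf Z}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}\newcommand{\mf}{\mathfrak}\newcommand{\ov}{\overline}
\DeclareMathOperator{\OO}{O}\DeclareMathOperator{\PO}{PO}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\PU}{PU}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fix}{Fix}\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Hom}{Hom}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
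\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Representations preserving a form of finite index]{Classification of representations preserving a Hermitian form of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the infinite dimensional irreducible representations of connected Lie groups that preserve an indefinite Hermitian form of finite index. Among simple groups, only those locally isomorphic to $\SO(1,n)$ or $\SU(1,n)$ have any, and we list them for every value of the index. This extends a theorem of Duchesne from higher rank to all ranks and answers a question of Monod--Py and Py--S\'anchez.

We also classify the irreducible homomorphisms $\PO^o_\K(p,\infty)\to\PO_\LL(q,\infty)$ for all $p,q\geq1$, assuming neither geometric density nor continuity. To do so we prove that the groups $\OO_\K(p,\infty)$ have the automatic continuity property.
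\end{abstract}
\maketitle

\section{Introduction}

Between unitary representations and finite dimensional ones lie the representations that preserve a Hermitian form of signature $(p,\kappa)$, with $p$ finite, on a Hilbert space over $\K=\R$, $\C$ or $\HH$. The integer $p$ is the \emph{index} of the form. Its isometry group $\OO_\K(p,\kappa)$ acts on a non-positively curved symmetric space $\cX_\K(p,\kappa)$, and we write $\kappa=\infty$ in the infinite countable case. We call a continuous representation of a Lie group \emph{exotic} if it is irreducible and preserves such a form with $p\geq1$ and $\kappa$ infinite.

Duchesne proved that simple Lie groups of real rank at least $2$ have no exotic representation \cite[Theorem 1.1]{D1}, and Viola obtained a non-Archimedean analogue \cite{V}. Groups of rank one do have some. The group $\SL_2(\C)$ was treated by Ismagilov \cite{Ism}. Monod and Py classified the representations $\PO(1,n)\to\PO(1,\infty)$ \cite{MP1}. In the complex hyperbolic case, examples of index $1$ were built by Monod \cite{M}. The classification in index $1$ was recently completed by Ruiz Stolowicz \cite{RS} for $\PU(1,1)$ (see also the work of Liang, Long and Viola cited in \cite{WY}) and by Wang and Yang \cite{WY} for $\PU(1,n)$.

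Much less is known in higher index. The spherical principal series of $\SO^o(1,n)$ gives real examples of index $\binom{n-1+m}{m}$, and the values $2\leq p<n$ have been excluded for $n\geq5$ \cite{MP1,PS}. Whether there are other examples is asked in \cite[\S1.2]{PS}, following \cite[Problem 5.2]{MP1}, and the rank one case is left open in \cite{D1}.\\

Our first result covers all connected Lie groups and all indices. The representations in the statement are constructed in Section~\ref{sec:exotic}. Their spaces are spanned by vectors indexed by the unit sphere of $\R^n$ or $\C^n$, with Gram kernel $\pm(1-z\cdot z')^t$ for $\pi_t$ and $\pm(1-z\cdot z')^a(1-z'\cdot z)^b$ for $\pi_{a,b}$. We write $\N=\{0,1,2,\dots\}$.

\begin{thm}\label{main}
Let $G$ be a simply connected simple Lie group with Lie algebra $\g$. Up to isomorphism and without repetition, its exotic complex representations are the following.
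\begin{enumerate}
\item[(i)] If $\g=\mf{so}(1,n)$ with $n\geq3$: the representations $\pi_t$ with $t>0$, $t\notin\N$. The index is $\binom{n-1+m}{m}$, where $m=\lfloor t\rfloor$.
\item[(ii)] If $\g=\mf{su}(1,n)$ with $n\geq2$: the representations $\pi_{t,0}$ and $\pi_{0,t}$ with $t>0$, $t\notin\N$. The index is the sum of the $\binom{n-1+j}{j}$ over $0\leq j\leq m$ with $j\equiv m \bmod 2$, where $m=\lfloor t\rfloor$.
\item[(iii)] If $\g=\mf{su}(1,1)\simeq\mf{so}(1,2)$: the representations $\pi_{a,b}$ with $(a,b)\in[m,m+1]^2\setminus\Z^2$ for some $m\in\N$. The index is $m+1$.
\item[(iv)] In all other cases, including $\mf{sp}(1,n)$ with $n\geq2$ and $\mf f_{4(-20)}$, there is none.
\end{enumerate}
The exotic complex representations of an arbitrary simply connected Lie group $G$ are the products $\tau\otimes(\pi\circ f)$. Here $\tau$ is a finite dimensional irreducible unitary representation of $G$, $f$ is a quotient map onto one of the groups in \textup{(i)--(iii)}, and $\pi$ belongs to the corresponding list.
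\end{thm}

The real and quaternionic representations are read off from this list (Lemma~\ref{fields}), and so are the projective ones (Lemma~\ref{lift}). In particular, the question of \cite{PS} has a positive answer.

\begin{cor}\label{corPS}
Let $n\geq2$ and $p\geq1$. Every continuous irreducible representation $\SO^o(1,n)\to\OO_\R(p,\infty)$ is the completion of a member of the spherical principal series. One exists if and only if $p=\binom{n-1+m}{m}$ for some $m\in\N$.
\end{cor}

Duchesne's theorem is stated as a splitting, for representations without invariant isotropic subspace. This hypothesis can be dropped, and the hypothesis on the rank can be replaced by the optimal one.

\begin{thm}\label{splitting}
Let $G$ be a connected simple linear Lie group which is not locally isomorphic to any $\SO(1,n)$ or $\SU(1,n)$. For every continuous representation $G\to\PO_\K(p,\kappa)$, the underlying space is an invariant orthogonal sum $E\oplus\cK$, where $E$ is finite dimensional and $\cK$ is negative definite.
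\end{thm}

By Theorem~\ref{main}, this fails for each of the excluded groups. The proof combines Theorem~\ref{main} with a vanishing theorem of Fisher and Hitchman \cite{FH}.

The proof of Theorem~\ref{main} uses neither lattices nor harmonic maps, which are the tools of \cite{D1}. An exotic representation contains a highest weight vector. If this vector generated a finite dimensional space under the subgroup attached to each simple root, the whole representation would be finite dimensional. In higher rank the index bounds these dimensions, through a use of centralizers in the spirit of Margulis. In rank one we test the vector against subgroups of type $\SO(1,3)$ and $\SU(1,2)$, where the question becomes one about the signs of a boundary kernel. Boundary kernels are also the main tool in index $1$ \cite{RS,WY}.\\

We turn to infinite dimensional source groups. Let $\PO^o_\K(p,\kappa)$ be $\PO_\K(p,\kappa)$ if $\K\neq\R$, and the image of the orthochronous group $\OO^o_\R(p,\kappa)$ if $\K=\R$. For $p\geq2$, continuous geometrically dense representations $\PO_\K(p,\kappa)\to\PO_\LL(q,\kappa')$ are isomorphisms \cite[Theorem 1.2]{D1}. For $p=1$ and $\K=\R$ or $\C$ there are self-representations $\rho_t$, $0<t<1$ \cite{MP2,M}. Together with the identity and complex conjugation, they account for all irreducible self-representations \cite{MP2,WY}. We allow every $p$, every target and every irreducible representation.

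\begin{thm}\label{quad}
Let $p,q\geq1$, let $\kappa,\kappa'$ be infinite cardinals and let $\K,\LL\in\{\R,\C,\HH\}$. Let $\rho\colon\PO^o_\K(p,\kappa)\to\PO_\LL(q,\kappa')$ be an irreducible homomorphism. If $\kappa$ or $\kappa'$ is uncountable, assume that $\rho$ is continuous. Then $\rho$ is isomorphic to one of the following.
\begin{itemize}
\item If $\K=\R$: the standard representation or, when $p=1$, some $\rho_t$, with scalars extended to $\LL$.
\item If $\K=\C$: the standard representation or, when $p=1$, some $\rho_t$, or the complex conjugate of one of these. In this case $\LL=\C$.
\item If $\K=\HH$: the standard representation, with scalars restricted to $\LL$.
\end{itemize}
\end{thm}

Continuity comes for free in the countable case because of the next statement, which answers a question from the introduction of \cite{D1}. The case of $\PO_\R(1,\infty)$ is due to Duchesne \cite{D2}. Like him, we start from a theorem of Tsankov \cite{T}.

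\begin{thm}\label{auto}
Let $p\geq1$. Every homomorphism from $\OO_\K(p,\infty)$, from $\OO^o_\R(p,\infty)$ or from one of their projective quotients to a separable topological group is continuous.
\end{thm}

\begin{rem}
Two questions are not addressed. We do not describe the non-split extensions that occur for $\SO(1,n)$ and $\SU(1,n)$. We also keep the continuity assumption for Lie groups; it cannot be removed from Theorem~\ref{main}, as the wild representations in \cite{M} show.
\end{rem}

\tableofcontents

\section{Hermitian forms of finite index}

A \emph{Pontryagin space} $\cH$ is a Hilbert space with a strongly non-degenerate Hermitian form $\langle\,,\rangle$ of signature $(p,\kappa)$, with $p$ finite. Complex forms are linear in the first variable, and \emph{isotropic} means totally isotropic. A representation is a strongly continuous homomorphism to the isometry group $\OO(\cH)$. It is \emph{irreducible} if it has no proper non-zero closed invariant subspace, and \emph{strictly indefinite} if $p\geq1$ and $\kappa$ is infinite. We use the following standard facts; see \cite{IKL} for the first three.

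\begin{itemize}
\item[(P1)] A non-negative subspace has dimension at most $p$. A closed non-degenerate subspace $W$ is a Pontryagin space and $\cH=W\oplus W^\perp$.
\item[(P2)] Every dense subspace contains an orthonormal family $e_1,\dots,e_p$ of positive vectors. The formula $\|x\|^2=2\sum|\langle x,e_i\rangle|^2-\langle x,x\rangle$ defines a Hilbert norm giving the topology. Hence $\|g\|^2=\|g^{-1}\|^2\leq1+2\sum\|ge_i\|^2$ for $g\in\OO(\cH)$.
\item[(P3)] A Hermitian kernel with exactly $p$ positive squares is the Gram kernel of a total family in a Pontryagin space of index $p$. This space and family are unique up to isomorphism.
\item[(P4)] A bounded subgroup of $\OO(\cH)$ preserves a positive definite subspace of dimension $p$, since it fixes a point of the CAT(0) space $\cX_\K(p,\kappa)$.
\item[(P5)] Over $\C$, a commuting family in $\OO(\cH)$ preserves a non-negative subspace of dimension $p$ (Naimark \cite{N1}).
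\end{itemize}

One observation will be used constantly: \emph{if an isometry acts on a subspace by a scalar of modulus different from $1$, this subspace is isotropic, and so has dimension at most $p$.}

The next lemma is a form of Naimark's version of Lie's theorem \cite{N2}.

\begin{lem}\label{lie}
Let $\pi$ be a complex representation of index $p\geq1$ of a connected solvable Lie group $S$. The set $Y$ of characters of $S$ that have a non-negative eigenvector is finite and non-empty. If $\pi$ extends to a connected group in which $S$ is normal, this group preserves the eigenspace of each $\chi\in Y$.
\end{lem}

\begin{proof}
Eigenvectors for $\chi$ and $\chi'$ are orthogonal unless $\chi\ov{\chi'}=1$. Orthogonal non-negative vectors span a non-negative subspace, so $|Y|\leq2p$. A connected group normalizing $S$ permutes the finite set $Y$ continuously, hence trivially.

We show that $Y\neq\emptyset$ by induction on $\dim S$. We may assume that $S=\R\ltimes S'$. Let $W$ be an eigenspace of $S'$ containing a non-zero non-negative vector; it is $S$-invariant. If $W$ is degenerate, apply Lie's theorem to its radical, which is isotropic and finite dimensional. Otherwise $W$ is a Pontryagin space of positive index on which $\pi(S)$ is commutative, and (P5) applies.
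\end{proof}

\begin{lem}\label{unbounded}
In an irreducible strictly indefinite representation, no non-zero vector has a bounded orbit.
\end{lem}

\begin{proof}
Otherwise the vectors with bounded orbit form a dense subspace. The representation is then bounded by (P2), and reducible by (P4).
\end{proof}

\begin{lem}[Ismagilov \cite{Ism}]\label{decomp}
A representation without non-zero invariant isotropic subspace is the orthogonal sum of a negative definite one and of finitely many irreducible ones of positive index.
\end{lem}

\begin{proof}
Closed invariant subspaces are non-degenerate, since their radicals are invariant. Let $\cK$ be the closed span of a maximal orthogonal family of closed invariant negative definite subspaces. Then $\cK$ is negative definite, and all non-zero closed invariant subspaces of $\cK^\perp$ have positive index. An invariant orthogonal decomposition of $\cK^\perp$ thus has at most $p$ terms. Take one with as many terms as possible.
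\end{proof}

\begin{lem}\label{schur}
Let $\sigma$ be an irreducible strictly indefinite complex representation. Its commutant is $\C$, and every bounded intertwiner $T$ from $\sigma$ to another representation is a multiple of an isometric embedding with closed range.
\end{lem}

\begin{proof}
Adjoints are taken with respect to the forms. A self-adjoint operator $B$ has an eigenvector, by (P5) applied to the group $e^{isB}$. If $B$ commutes with $\sigma$, it is therefore scalar. This gives the first claim, and shows that $T^*T=c\in\R$. If $c\leq0$, the image under $T$ of a negative definite subspace of finite codimension is non-negative, hence finite dimensional. Then $\ker T\neq0$, so $T=0$. If $c>0$, then $T/\sqrt c$ is isometric and left invertible.
\end{proof}

If $\cH$ is real, let $\cH_\C$ be its complexification. If $\cH$ is quaternionic, let $\cH_\C$ be the underlying complex Pontryagin space. In both cases the $\K$-structure is given by an antilinear isometry $J$ of $\cH_\C$, with $J^2=1$ or $J^2=-1$ respectively. We say that a complex representation is \emph{of type} $\K$ if it is of the form $\cH_\C$ for a representation $\cH$ over $\K$.

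\begin{lem}\label{fields}
Let $\cH$ be an irreducible strictly indefinite representation over $\K=\R$ or $\HH$. Then $\cH_\C$ contains an irreducible strictly indefinite representation $\sigma$. If $\sigma$ is of type $\K$, then $\cH$ is its $\K$-form. If not, then $\cH_\C=\sigma\oplus\ov\sigma$, and $\cH$ is $\sigma$ viewed over $\R$ when $\K=\R$, and $\sigma\otimes_\C\HH$ when $\K=\HH$.
\end{lem}

\begin{proof}
If $W\subset\cH_\C$ is non-zero and invariant, then $W+JW$ is dense. So $W$ is infinite dimensional, and Lemma~\ref{decomp} provides $\sigma$. The projection of $J\sigma$ to $\sigma^\perp$ has dense range. By Lemma~\ref{schur}, $\sigma^\perp$ is zero or isomorphic to $\ov\sigma$.

We conclude as for unitary representations. If $\cH_\C=\sigma$, then $J$ is unique up to a scalar of modulus $1$. If $\sigma\not\simeq\ov\sigma$, then $J$ exchanges the two summands. In the remaining case $\cH_\C=\sigma\otimes\C^2$ and $J=J_0\otimes j$, where $j$ is an antiunitary map of $\C^2$ with $j^2=\pm1$. As $j$ has no invariant line, $j^2=-1$. This determines $j$ up to conjugacy and shows that $\sigma$ is not of type $\K$.
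\end{proof}

\section{The topology of the orthogonal groups}

We give $\OO_\K(p,\kappa)$ the strong operator topology. As in \cite{D1}, its quotient $\PO_\K(p,\kappa)$ by the central scalars carries the topology of pointwise convergence on $\cX_\K(p,\kappa)$. Fix an orthogonal decomposition $\cH=\cH_+\oplus\cH_-$ into non-zero definite subspaces.

\subsection{Lifting projective representations}

\begin{lem}\label{lift}
The topology of $\PO_\K(p,\kappa)$ is the quotient topology. A continuous homomorphism from a connected Lie group $G$ to $\PO_\K(p,\kappa)$ lifts to a representation of a connected Lie group which is a central extension of $G$. If $G$ is simply connected and semisimple, it lifts uniquely to a representation of $G$.
\end{lem}

\begin{proof}
The quotient map is clearly continuous. Conversely, let $g_i\to1$ pointwise on $\cX_\K(p,\kappa)$. Write $g_i=h_i\cdot(\alpha_i\oplus\beta_i)$, where $h_i\to1$ in norm, $\alpha_i\in\OO(\cH_+)$ and $\beta_i\in\OO(\cH_-)$. Points of the symmetric space are graphs of strict contractions $T\colon\cH_+\to\cH_-$, and $\alpha_i\oplus\beta_i$ acts by $T\mapsto\beta_iT\alpha_i^{-1}$. Along a subnet, $\alpha_i\to\alpha$ and hence $\beta_iT\to T\alpha$ for all $T$. Taking $T$ of rank one, we see that $\alpha$ preserves every line, and that $\alpha x=xc$ with $x\neq0$ implies $\beta_iy\to yc$ for all $y\in\cH_-$. So $c$ does not depend on $x$, and it is central by linearity in $y$. Thus every subnet of $(g_i)$ has a subnet converging strongly to a central scalar, which proves the first claim.

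The pull-back of $\OO_\K(p,\kappa)$ to $G$ is therefore a topological central extension of $G$ by $\{\pm1\}$ or by the circle, and so a Lie group. If $G$ is simply connected and semisimple, it splits uniquely by Whitehead's lemmas.
\end{proof}

\subsection{Automatic continuity}

For a finite dimensional non-degenerate subspace $F$, let $\Fix(F)$ be its pointwise stabilizer. Let $B_\varepsilon$ be the set of isometries $g$ with $\|g-1\|<\varepsilon$.

\begin{lem}\label{nbhd}
The set $B_\varepsilon\Fix(F)$ is a neighborhood of $1$ in the strong topology.
\end{lem}

\begin{proof}
Let $\Pi_F$ be the orthogonal projection to $F$, and set $T=g\Pi_F+(1-\Pi_{gF})(1-\Pi_F)$. If $g$ is close to $1$ on $F$, then $T$ is close to $1$ in norm. Moreover $T^*T$ is the identity on $F$. So $h=T(T^*T)^{-1/2}$, defined by the binomial series, is an isometry which is close to $1$ in norm and agrees with $g$ on $F$.
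\end{proof}

\begin{proof}[Proof of Theorem~\ref{auto}]
Automatic continuity passes to quotients. So let $\rho$ be a homomorphism from $G=\OO_\K(p,\infty)$ or $\OO^o_\R(p,\infty)$ to a separable group. Fix an orthonormal basis $(e_i)$ of $\cH$ whose first $p$ vectors span $\cH_+$. Let $F_k$ be the span of $e_1,\dots,e_k$, and $S=\Fix(F_p)$. If $\K\neq\HH$, set $S_1=S_2=S_3=S$. If $\K=\HH$, let $S_1,S_2,S_3$ be the subgroups of $S$ made of the matrices with entries in $\R[i]$, $\R[j]$, $\R[k]$ respectively. Tsankov's theorem \cite{T} states that the orthogonal and unitary groups of a separable infinite dimensional Hilbert space have automatic continuity. So $\rho$ is continuous on every conjugate of $S_r$.

\emph{Step 1: $\rho$ is continuous for the norm topology.} For this topology, the groups above are Banach--Lie groups, whose Lie algebras $\g,\mf s,\mf s_r$ consist of bounded skew-adjoint operators. Decomposing matrix entries gives $\mf s=\mf s_1+\mf s_2+\mf s_3$.

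We claim that $\g$ is a sum of finitely many conjugates of $\mf s$. Let $F=F_{p+4}$ and $F_-=F\cap\cH_-$. Then $\g$ is the sum of $\mf o(F)$, of $\mf o(F^\perp)\subset\mf s$, and of the span of the operators $xy^*-yx^*$ with $x\in F$ and $y\in F^\perp$. Let $g$ range over the identity component of $\OO(F)$. The conjugate $g\mf sg^{-1}$ contains $\mf o(gF_-)$, and contains $xy^*-yx^*$ whenever $x\in gF_-$. The spaces $gF_-$ span $F$. The algebras $\mf o(gF_-)$ span the ideal of $\mf o(F)$ generated by $\mf o(F_-)$, which is all of $\mf o(F)$. Since $F$ is finite dimensional, finitely many $g$ suffice, and the claim follows.

The multiplication map from a suitable finite product of conjugates of the $S_r$ to $G$ thus has surjective differential at the identity. By the Lyusternik--Graves open mapping theorem, it is open at the identity for the norm topologies. This proves Step~1.

\emph{Step 2: any neighborhood $U$ of $1$ in the target contains $\rho(\Fix(F_k))$ for large $k$.} The groups $S_r\cap\Fix(F_k)$ are eventually contained in any strong neighborhood of $1$. This settles the cases $\K\neq\HH$. If $\K=\HH$, the open mapping theorem shows that $S_1S_2S_3$ contains a norm neighborhood of $1$ in $S$. By the spectral theorem, each element of $S$ is $\exp X$ with $X\in\mf s$ and $\|X\|\leq\pi$. Hence $S=(S_1S_2S_3)^d$ for some $d$. A shift of the basis identifies $S$ with $\Fix(F_k)$ and $S_r$ with $S_r\cap\Fix(F_k)$, so the same $d$ works for all $k$. This proves Step~2.

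For suitable $\varepsilon$ and $k$ we get $\rho(B_\varepsilon\Fix(F_k))\subset U^2$, and Lemma~\ref{nbhd} concludes.
\end{proof}

\section{Exotic representations of $\SO(1,n)$ and $\SU(1,n)$}\label{sec:exotic}

In this section $L$ is the universal cover of $\SO^o(1,n)$ with $n\geq3$ (the real case, $\K=\R$) or of $\SU(1,n)$ with $n\geq1$ (the complex case, $\K=\C$). All representations are complex.

\subsection{Boundary kernels}

Let $\Sigma$ be the unit sphere of $\K^n$, and let $z\cdot z'$ be the scalar product. The map $(z,u)\mapsto e^u(1,z)$ is a covering from $\Sigma\times\K$ onto the isotropic cone of $\K^{1,n}$ (onto its future half in the real case). The action of $L$ lifts to $\Sigma\times\K$ and commutes with translations in $u$. For $\xi=(z,u)$ and $\xi'=(z',u')$ with $z\neq z'$, set
$$\ell(\xi,\xi')=u+\ov{u'}+\log(1-z\cdot z'),$$
with the principal branch. This is a continuous logarithm of the invariant form, so it is invariant under the connected group $L$.

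Let $a,b$ be real numbers with $t=a+b>0$. The formula
$$\Phi=\exp(a\ell+b\ov\ell),$$
extended by $0$ when $z=z'$, defines a continuous invariant Hermitian kernel. In the real case it depends only on $t$. We identify $\Sigma$ with $\Sigma\times\{0\}$.

Fix $z_0\in\Sigma$, and let $P=MAN$ be its stabilizer. The group $A=\{a_s\}$ multiplies $(1,\pm z_0)$ by $e^{\pm s}$. There is a homomorphism $u\colon P\to\K$ with $h\cdot(z_0,0)=(z_0,u(h))$, and we set $\chi_{a,b}=\exp(au+b\ov u)$. In the complex case, $u$ identifies the abelianization of $P$ with $\C$ if $n\geq2$, and with $\R+i\pi\Z$ if $n=1$. So $\chi_{a,b}$ determines $(a,b)$ if $n\geq2$, and determines it modulo $\Z(1,-1)$ if $n=1$.

The numbers of positive and negative squares of $\Phi$ are the numbers of positive and negative eigenvalues of the integral operator it defines on $L^2(\Sigma)$. These eigenvalues are those of the classical intertwining operators (compare \cite{JW}), and we recall the computation. Write $(x)_j=x(x+1)\cdots(x+j-1)$.

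\begin{lem}\label{eigen}
In the real case, the eigenvalue of $\Phi$ on spherical harmonics of degree $j$ is a positive multiple of $(-t)_j$. In the complex case, the eigenvalue on harmonics of bidegree $(j,k)$ is a positive multiple of $A_jB_k$, where
$$A_j=\frac{(-a)_j}{\Gamma(n+b+j)},\qquad B_k=\frac{(-b)_k}{\Gamma(n+a+k)}.$$
All bidegrees occur if $n\geq2$. If $n=1$, those with $jk=0$ occur.
\end{lem}

\begin{proof}
In the real case, the Funk--Hecke and Rodrigues formulas and $j$ integrations by parts give a positive multiple of $(-t)_j\int_{-1}^1(1-s)^{t-j}(1-s^2)^{j+(n-3)/2}ds$.

In the complex case, let $f$ be harmonic of bidegree $(j,k)$. The integral of $(z\cdot z')^l(z'\cdot z)^{l'}f(z')$ over $z'\in\Sigma$, for the invariant probability measure, vanishes unless $l-j=l'-k=s\geq0$. In that case it equals
$$\frac{(n-1)!\;l!\;l'!}{s!\,(n-1+j+k+s)!}\,f(z).$$
Indeed, by Wick's formula the corresponding Gaussian integral is $l!\,l'!\,f(z)/s!$, since the contractions inside a harmonic polynomial vanish. Expand $(1-r\,z\cdot z')^a(1-r\,z'\cdot z)^b$ and let $r\to1$, using dominated convergence. The eigenvalue is
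$$(n-1)!\sum_{s\geq0}\frac{(-a)_{j+s}(-b)_{k+s}}{s!\,(n-1+j+k+s)!}=(n-1)!\,\Gamma(n+t)A_jB_k,$$
by Gauss's evaluation of ${}_2F_1(j-a,k-b;n+j+k;1)$.
\end{proof}

We call a parameter \emph{admissible} if it appears in Theorem~\ref{main}\,(i)--(iii).

\begin{lem}\label{signs}
The following are equivalent.
\begin{enumerate}
\item The kernel $\Phi$ has infinite rank, and $\Phi$ or $-\Phi$ has finitely many positive squares.
\item The parameter is admissible (after translation by a unique element of $\Z(1,-1)$ if $n=1$).
\end{enumerate}
The number of positive squares is then the index given in Theorem~\ref{main}.
\end{lem}

\begin{proof}
If $t\in\N$, then $(-t)_j=0$ for large $j$. If $t\notin\N$ and $m=\lfloor t\rfloor$, then $(-t)_j$ has sign $(-1)^j$ for $j\leq m$ and sign $(-1)^{m+1}$ for $j>m$. The exceptional sign therefore occurs for $j\leq m$ with $j\equiv m\bmod2$. In the real case the harmonics of these degrees have total dimension $\binom{n-1+m}{m}$, which settles this case. The same count applies to the complex parameters $(t,0)$ and $(0,t)$, since the harmonics of bidegree $(j,0)$ form a space of dimension $\binom{n-1+j}{j}$.

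Consider the complex case with $n\geq2$, and assume (1). Suppose that $a>0$, and let $j=\lceil a\rceil-1$. Then $j-a<0$ and $n+b+j\geq n+t-1>0$. So $A_j$ and $A_{j+1}$ are non-zero and have opposite signs. By (1), only finitely many $B_k$ are non-zero, which means that $b\in\N$. In the same way, $b>0$ implies $a\in\N$. If $a$ and $b$ were both positive, $\Phi$ would thus have finite rank. Since $a+b>0$, the parameter is $(t,0)$ or $(0,t)$.

Finally let $n=1$. The eigenvalues are positive multiples of
$$c_j=\frac{(-1)^j}{\Gamma(1+a-j)\Gamma(1+b+j)},\qquad j\in\Z.$$
By the reflection formula, $c_j$ is a positive multiple of $-\sin\pi a$ for $j\gg0$, and of $-\sin\pi b$ for $j\ll0$. So (1) holds if and only if $(a,b)\notin\Z^2$ and $\sin\pi a\sin\pi b\geq0$. This means that a translate of $(a,b)$ lies in some $[m,m+1]^2\setminus\Z^2$. This translate is unique, and $m\geq0$ because $t>0$. For $(a,b)$ in this square, $c_j$ has sign $(-1)^j$ if $|j|\leq m$, and is zero or of sign $(-1)^{m+1}$ if $|j|>m$. The exceptional sign occurs $m+1$ times.
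\end{proof}

\subsection{Construction and characterization}

For an admissible parameter, choose the sign for which $\pm\Phi$ has finitely many positive squares. By (P3), $\pm\Phi$ is the Gram kernel of a total family $(v_\xi)$ in a Pontryagin space, and $v_{(z,u)}=e^{au+b\ov u}v_z$. The group $L$ acts by $v_\xi\mapsto v_{g\xi}$. This defines $\pi_t$ in the real case and $\pi_{a,b}$ in the complex case.

\begin{prop}\label{exist}
These representations are exotic and pairwise non-isomorphic.
\end{prop}

\begin{proof}
Let $\pi$ be one of them. Apply (P2) with the $e_i$ in the span of the $v_\xi$. It shows that $\xi\mapsto v_\xi$ is continuous and that $\pi$ is locally bounded. So $\pi$ is strongly continuous, and it is strictly indefinite by Lemma~\ref{signs}.

Write $a_s(z,0)=(z_s,u_s)$ for $s\geq0$. We have $e^{u_s}=\cosh s+(z\cdot z_0)\sinh s$, so $\re u_s\leq s$. By (P2), the operators $e^{-ts}\pi(a_s)$ are uniformly bounded. If $z\neq-z_0$, then $z_s\to z_0$ and $u_s-s$ converges. If $z=-z_0$, then $u_s=-s$. Hence $e^{-ts}\pi(a_s)$ converges strongly to a projection $T$ onto $\C v_{z_0}$, and $\langle Tx,v_{-z_0}\rangle=\langle x,v_{-z_0}\rangle$ for all $x$.

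The vectors $v_{\pm z_0}$ are cyclic. So a non-zero closed invariant subspace contains some $x$ with $\langle x,v_{-z_0}\rangle\neq0$. It then contains $Tx\neq0$, hence $v_{z_0}$, hence everything. Finally, $t$, the line $\C v_{z_0}$ and the character $\chi_{a,b}$ of $P$ on this line are determined by $\pi$.
\end{proof}

Note that $\ov{\pi_{a,b}}\simeq\pi_{b,a}$. The representations $\pi_t$ and $\pi_{a,a}$ have real kernels, so they are of real type. The others are not self-conjugate.

\begin{lem}\label{kernel}
Let $\pi$ be a representation of $L$, and let $v$ be an isotropic eigenvector of $P$ with character $\chi$. Assume that $\varphi(g)=\langle\pi(g)v,v\rangle$ is not identically zero. Then $\chi=\chi_{a,b}$ for real numbers $a,b$ with $a+b>0$, and $\varphi(g)=c\,\Phi(g(z_0,0),(z_0,0))$ for some real $c\neq0$.
\end{lem}

\begin{proof}
For $h,h'\in P$ we have
\begin{equation}\label{equiv}
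\varphi(h^{-1}gh')=\ov{\chi(h)}\chi(h')\varphi(g).
\end{equation}
Let $w$ be a Weyl element. Since $PwP$ is dense, $\varphi(w)\neq0$, and $\varphi$ is determined by $\chi$ and $\varphi(w)$. Taking $g=w$ gives $\ov{\chi(h)}\chi(w^{-1}hw)=1$ for $h\in MA$. As $w$ inverts $A$, the character $\chi$ is real on $A$. In the real case, $M$ is either perfect or a circle inverted by $w$, so $\chi$ is trivial on $M$. In the complex case $w$ centralizes $M$, so $\chi$ is unitary on $M$. Thus $\chi=\chi_{a,b}$ with $a,b$ real.

Let $\ov N=wNw^{-1}$. As $\ov NP$ is dense, $\varphi(\ov n)\neq0$ for some $\ov n\in\ov N$. When $s\to+\infty$,
$$e^{-2(a+b)s}\varphi(\ov n)=\varphi(a_s\ov na_{-s})\longrightarrow\varphi(1)=0.$$
So $a+b>0$. The function $g\mapsto\Phi(g(z_0,0),(z_0,0))$ also satisfies \eqref{equiv} and is non-zero at $w$. Hence $\varphi$ is a multiple of it, and the factor is real by Hermitian symmetry.
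\end{proof}

A vector is \emph{$L$-finite} if its orbit spans a finite dimensional space.

\begin{prop}\label{scalar}
Let $\pi$ be a representation of $L$, and let $v$ be an isotropic eigenvector of $P$ which is not $L$-finite. Then its character is $\chi_{a,b}$ for an admissible parameter. If $v$ is cyclic, then $\pi$ is isomorphic to the corresponding representation $\pi_t$ or $\pi_{a,b}$.
\end{prop}

\begin{proof}
The radical of the span of $\pi(L)v$ is isotropic, hence finite dimensional. So the Gram kernel of the orbit has infinite rank, and it has finitely many positive squares. Apply Lemmas~\ref{kernel} and~\ref{signs}, and then (P3).
\end{proof}

\section{Representations of finite dimensional Lie groups}

\subsection{Highest weight vectors}

Until \S\ref{ss:proofs}, $G$ is a simply connected semisimple Lie group and $\pi$ is an exotic complex representation of $G$. We use the standard structure theory \cite{Kn}. Let $G=KAN$ be an Iwasawa decomposition, $M$ the centralizer of $A$ in $K$, and $P=MAN$. Let $\mf h=\mf t\oplus\mf a$ be a Cartan subalgebra with $\mf t\subset\mf m$, and order the roots of $(\g_\C,\mf h_\C)$ compatibly with $N$. A root is \emph{imaginary} if it vanishes on $\mf a$. The other simple roots restrict to simple restricted roots. The conjugate $\ov\gamma$ of a root $\gamma$ is equal to $\gamma$ on $\mf a$ and to $-\gamma$ on $\mf t$.

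\begin{lem}\label{top}
There is a non-zero isotropic $P$-invariant subspace $V$ on which $M$ acts irreducibly, $N$ acts trivially and $A$ acts by a character $e^\lambda$. Moreover $\re\lambda>0$ on the open Weyl chamber.
\end{lem}

\begin{proof}
The center of $G$ acts by scalars (Lemma~\ref{schur}) and is cocompact in $K$, so $\pi(K)$ is bounded. By Lemma~\ref{lie}, $AN$ has an eigenvector. Its character is trivial on $N$; call it $e^\lambda$. If $\re\lambda=0$, this vector has a bounded orbit under $G=KAN$, contradicting Lemma~\ref{unbounded}. So the eigenspace is isotropic and finite dimensional. It is $M$-invariant, and we take for $V$ an irreducible $M$-submodule.

Let $\ov N$ be the group opposite to $N$. The span of $\pi(G)V$ is dense, and so is $\ov NP$. Hence $\langle\pi(\ov n)v,v'\rangle\neq0$ for some $\ov n\in\ov N$ and $v,v'\in V$. For $X$ in the open chamber and $s\to+\infty$,
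$$e^{-2s\re\lambda(X)}\langle\pi(\ov n)v,v'\rangle=\langle\pi(e^{sX}\ov ne^{-sX})v,v'\rangle\longrightarrow\langle v,v'\rangle=0.\qedhere$$
\end{proof}

Since $\pi(M)$ is bounded, $V$ is a sum of weight spaces for $\mf h$. Let $v_0\in V$ be a highest weight vector, and let $\Lambda$ be its weight.

\begin{lem}\label{bad}
There is a non-imaginary simple root $\gamma$ with the following property: $v_0$ is not $L$-finite for any connected subgroup $L$ whose complexified Lie algebra contains $\g_\gamma$ and $\g_{-\gamma}$.
\end{lem}

\begin{proof}
Assume the contrary. For a smooth vector $x$, the function $F_x(g)=\langle\pi(g)v_0,x\rangle=\langle v_0,\pi(g^{-1})x\rangle$ is smooth. Let the enveloping algebra $\mathcal U$ of $\g_\C$ act by left invariant differential operators, and let $\mathcal I$ be the left ideal annihilating all the $F_x$.

If $v_0$ is $L$-finite and $D$ lies in the enveloping algebra of $L$, then $DF_x(g)=\langle\pi(g)\,d\pi(D)v_0,x\rangle$. Taking $L$ to be the identity component of $P$, we see that $\mathcal I$ contains the positive root spaces, the elements $X-\Lambda(X)$ for $X\in\mf h$, and a power of $\g_{-\gamma}$ for each imaginary simple root $\gamma$. By our assumption, it also contains a power of $\g_{-\gamma}$ for every other simple root. So $\mathcal U/\mathcal I$ is a highest weight module whose generator is killed by a power of each negative simple root vector. Such a module is finite dimensional \cite[\S21]{Hum}.

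Let $D_1=1,D_2,\dots,D_r$ span $\mathcal U/\mathcal I$. Along each curve $s\mapsto ge^{sX}$, the vector $(D_iF_x)_i$ solves a linear differential equation. If it vanishes at the identity, it therefore vanishes on $G$, and then $x=0$ because $v_0$ is cyclic. So the dense space of smooth vectors has dimension at most $r$, a contradiction.
\end{proof}

\subsection{Reduction to rank one}

\begin{prop}\label{higher}
The group $G$ has a simple factor of real rank one such that all the other non-compact simple factors act trivially.
\end{prop}

\begin{proof}
For a simple restricted root $\beta$, let $G_\beta$ be the connected subgroup generated by the root spaces $\g_{\pm\beta}$. It centralizes $\exp(\ker\beta)$, so this group acts on the span of $\pi(G_\beta)V$ by the character $e^\lambda$. If $\re\lambda$ is not proportional to $\beta$, this character is not unitary, and the span is finite dimensional. By Lemmas~\ref{bad} and~\ref{top}, it follows that $\re\lambda=c\alpha$ for some simple restricted root $\alpha$ and some $c>0$.

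Let $\beta\neq\alpha$ be another simple restricted root. The vectors of $V$ are $G_\beta$-finite and killed by $\g_\beta$. Using the $\mf{sl}_2$-triples attached to the elements of $\g_\beta$, we get $\lambda(\beta^\vee)\in\N$. On the other hand $\re\lambda(\beta^\vee)=c\,\alpha(\beta^\vee)\leq0$. So both numbers vanish, and $G_\beta$ fixes $V$.

Thus $\alpha$ is an isolated vertex of the restricted Dynkin diagram, and corresponds to a factor of rank one. The groups $G_\beta$ with $\beta\neq\alpha$ generate the product of the other non-compact factors. This normal subgroup has non-zero fixed vectors, so it acts trivially.
\end{proof}

\subsection{Groups of rank one}

\begin{prop}\label{rankone}
If $G$ is simple of real rank one, then $\g$ is $\mf{so}(1,n)$ or $\mf{su}(1,n)$, and $\dim V=1$.
\end{prop}

\begin{proof}
If $\g=\mf{su}(1,1)$, then $M$ is central and there is nothing to prove. In the other cases $M$ is connected. Let $\gamma$ be the root given by Lemma~\ref{bad}. In the usual coordinates, and up to a symmetry of the Satake diagram, it is as follows.
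$$\begin{array}{l|l|l|l}
\g&\mf m&\gamma&\ov\gamma\\ \hline
\mf{so}(1,n),\ n\geq3&\mf{so}(n-1)&\epsilon_0-\epsilon_1&\epsilon_0+\epsilon_1\\
\mf{su}(1,n),\ n\geq2&\mf u(n-1)&\epsilon_0-\epsilon_1&\epsilon_1-\epsilon_n\\
\mf{sp}(1,n),\ n\geq2&\mf{sp}(1)\oplus\mf{sp}(n-1)&\epsilon_2-\epsilon_3&\epsilon_1+\epsilon_3\\
\mf f_{4(-20)}&\mf{so}(7)&\frac12(\epsilon_1-\epsilon_2-\epsilon_3-\epsilon_4)&\frac12(\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_4)
\end{array}$$
The roots $\gamma,\ov\gamma$ form a basis of a closed subsystem. It has type $A_1\times A_1$ in the first row and type $A_2$ in the others. Conjugation exchanges $\gamma$ and $\ov\gamma$. So the root spaces $\g_{\pm\gamma},\g_{\pm\ov\gamma}$ generate the complexification of a subalgebra $\mf l\subset\g$, isomorphic to $\mf{so}(1,3)$ in the first row and to $\mf{su}(1,2)$ in the others.

Let $L$ be the simply connected group with Lie algebra $\mf l$. It has a connected minimal parabolic subgroup with Lie algebra $(\mf l\cap\mf h)\oplus(\mf l\cap\mf n)$. Every weight vector $v\in V$ is an isotropic eigenvector of this subgroup. In the notation of Section~\ref{sec:exotic}, $du$ is the highest weight of the standard representation of $L$. For $\mf{so}(1,3)$ it takes the value $1$ on both coroots $\gamma^\vee,\ov\gamma^\vee$. For $\mf{su}(1,2)$, $du$ and $d\ov u$ are the two fundamental weights. Proposition~\ref{scalar} therefore says the following. If $v$ has weight $\mu$ and is not $L$-finite, then
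\begin{itemize}
\item[(a)] in the first row, $\mu(\gamma^\vee)=\mu(\ov\gamma^\vee)\notin\Z$;
\item[(b)] in the other rows, one of $\mu(\gamma^\vee),\mu(\ov\gamma^\vee)$ is zero and the other is not an integer.
\end{itemize}
This applies to $v_0$, so $\Lambda(\delta^\vee)\notin\Z$ for some $\delta\in\{\gamma,\ov\gamma\}$. All weights $\mu$ of $V$ are congruent to $\Lambda$ modulo the root lattice, and so they all satisfy $\mu(\delta^\vee)\notin\Z$. Hence no weight vector of $V$ is $L$-finite, and (a) or (b) holds for \emph{every} weight $\mu$ of $V$. In case (b), this gives $\mu(\ov\delta^\vee)=0$.

We now use the invariance of the set of weights under the Weyl group of $\mf m$. For $\mf{so}(1,n)$, (a) says that the coordinate $\mu_1$ vanishes for all weights. So all weights vanish on $\mf t$, and $V$ is a line. For $\mf{su}(1,n)$, either $\mu_1=\mu_0$ for all weights, or $\mu_1=\mu_n$ for all weights. In both cases $\mu_1=\dots=\mu_{n-1}$. So $[\mf m,\mf m]$ acts trivially, and $V$ is a line.

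In the last two rows, the Weyl group of $\mf m$ contains an element acting by $-1$ on $\mf t$. This element exchanges $\delta$ and $\ov\delta$. It sends $\Lambda$ to a weight $\mu$ with $\mu(\ov\delta^\vee)=\Lambda(\delta^\vee)\neq0$, a contradiction.
\end{proof}

\subsection{Proofs of the classification and of the splitting}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
If $G$ is simple and $\pi$ is exotic, Propositions~\ref{higher}, \ref{rankone} and~\ref{scalar} show that $\pi$ is in the list. The converse is Proposition~\ref{exist}, and the indices are given by Lemma~\ref{signs}.

In general, let $G=R\rtimes S$ be a Levi decomposition, and let $\pi$ be exotic. By Lemma~\ref{lie}, $R$ acts by scalars. They form a $G$-invariant unitary character, which extends to a character of $G$ trivial on $S$. After twisting by its inverse, $\pi$ factors through $S$. By Proposition~\ref{higher}, it factors further through $L\times C$, where $L$ is simple of rank one and $C$ is compact. The $C$-isotypic components are closed and invariant, so there is only one, of type $\tau$ say. Then $\pi$ is the tensor product of $\tau$ with the representation of $L$ on $\Hom_C(\tau,\pi)$, which is exotic.

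Conversely, consider a product $\tau\otimes(\pi\circ f)$ as in the statement. The non-compact simple factor corresponding to $f$ acts trivially in $\tau$. So $\tau$ is irreducible on $\ker f$, and the product is irreducible by Burnside's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPS}]
Apply Lemma~\ref{fields} and Theorem~\ref{main}. If $n=2$, a generator of the center of the universal cover acts in $\pi_{a,b}$ by $e^{i\pi(a-b)}$, and $|a-b|<1$. So $\pi_{a,b}$ factors through $\SO^o(1,2)$ exactly when $a=b$. In all cases, we thus get the real form of the representation with kernel $\pm(1-z\cdot z')^t$ on the sphere of $\R^n$, where $t\notin\N$. The map $f\mapsto\int_\Sigma f(z)v_z\,dz$ identifies it with the completion of a member of the spherical principal series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{splitting}]
We may assume that $p,\kappa\geq1$. Lift the representation to the universal cover $\widetilde G$ by Lemma~\ref{lift}. By Theorem~\ref{main} and Lemma~\ref{fields}, irreducible representations of $\widetilde G$ of positive index are finite dimensional, over any $\K$. Together with Lemma~\ref{decomp}, this proves the theorem when there is no invariant isotropic subspace. It also shows that there is always a non-zero finite dimensional invariant subspace.

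Let $G_1$ be the largest linear quotient of $\widetilde G$. The kernel of $\widetilde G\to G_1$ is contained in the kernel of $\widetilde G\to G$, so it acts by scalars. It acts trivially on finite dimensional invariant subspaces, hence on the whole space. We thus have a representation of $G_1$, which is the group of real points of a simply connected algebraic group and has property~(T). For such a group, Fisher and Hitchman \cite[Theorem 1.2]{FH} proved that the continuous cohomology $H^1(G_1,F\otimes\cK)$ vanishes whenever $F$ is finite dimensional and $\cK$ is unitary.

We now prove the splitting for representations of $G_1$ by induction on $p$, the case $p=0$ being trivial. We may assume that there is an invariant isotropic subspace $I\neq0$. The Pontryagin space $I^\perp/I$ has smaller index, so it splits as $E'\oplus\cK$. The bounded projections $I^\perp\to I$ form an affine space on which $G_1$ acts continuously. Its linear part is $\Hom_\K(I^\perp/I,I)$, a direct summand of $(E'\oplus\cK)^*\otimes_\R I$. By the vanishing theorem, there is an invariant projection. Its kernel $W$ is closed, invariant and isomorphic to $E'\oplus\cK$. In particular $W$ is non-degenerate, and $\dim W^\perp=2\dim I$. Take $E=E'\oplus W^\perp$.
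\end{proof}

\section{Representations of $\PO_\K(p,\kappa)$ for $p\geq1$}

We first recall the representations $\rho_t$ of \cite{MP2,M}, for $\K=\R$ or $\C$ and $0<t\leq1$. Let $\Sigma$ be the unit sphere of a Hilbert space of dimension $\kappa$ over $\K$. The kernel $(1-z\cdot z')^t$ on $\Sigma$ has exactly one positive square, since all non-constant Taylor coefficients of $(1-x)^t$ are non-positive. For an isometry $g$ of $\K^{1,\kappa}$, orthochronous if $\K=\R$, write $g(1,z)=e^{u_g(z)}(1,gz)$ with $u_g$ continuous. As in Section~\ref{sec:exotic}, the formula $v_z\mapsto e^{tu_g(z)}v_{gz}$ defines a continuous irreducible projective representation $\rho_t$ of $\PO^o_\K(1,\kappa)$. The representation $\rho_1$ is the standard one.

\begin{proof}[Proof of Theorem~\ref{quad}]
Let $G=\PO^o_\K(p,\kappa)$, with underlying space $\cH=\cH_+\oplus\cH_-$. By Theorem~\ref{auto}, $\rho$ is continuous in all cases.

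\emph{Step 1: finite dimensional subgroups.} Fix subspaces $\cH_+\subset E_1\subset E_0$, where $E_1$ has signature $(p,p)$ and $E_0$ has signature $(p,p+3)$. Let $E$ range over the finite dimensional subspaces containing $E_0$. Let $G_E$ be the derived group of the identity component of $\OO(E)$, acting trivially on $E^\perp$. The union of the $G_E$ has dense image in $G$ \cite[\S3.2]{D1}. By Lemma~\ref{lift}, $\rho$ lifts compatibly to the universal covers $\widetilde G_E$. This gives an irreducible linear representation $\pi$ of their direct limit $\Gamma$. Let $\sigma$ be $\pi$ if $\LL=\C$, and the complex representation given by Lemma~\ref{fields} otherwise. Let $r$ be its index.

Choose Iwasawa decompositions $\widetilde G_E=K_EAN_E$ which increase with $E$, where $K_E$ is the stabilizer of $\cH_+$ and $A$ is supported on $E_1$. Let $\mf m^0_E\subset\mf m_E$ be the compact semisimple subalgebra supported on $E\cap E_1^\perp$. We have $\mf m_E=\mf m_{E_0}+\mf m_E^0$.

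\emph{Step 2: the groups $\sigma(K_E)$ are uniformly bounded.} It suffices to show that the stabilizer $K$ of $\cH_+$ in $G$ has bounded orbits in $\cX_\LL(q,\kappa')$. By continuity, there is a finite dimensional $F\subset\cH_-$ such that $S=\Fix(\cH_+\oplus F)$ has a bounded orbit. Choose $F'\subset\cH_-$ orthogonal to $F$ and of the same dimension. Let $C\subset K$ be the compact subgroup supported on $\cH_+\oplus F\oplus F'$. For $g\in K$, there is $s\in S$ with $sgF\subset F\oplus F'$, and then there is $c\in C$ with $csg\in S$. So $K=SCS$ has bounded orbits.

\emph{Step 3: a highest weight space.} By Lemma~\ref{lie}, the characters of $A$ having a non-negative eigenvector fixed by $N_E$ form a finite non-empty set, which decreases with $E$. Let $e^\lambda$ belong to all these sets. Split the space of $\sigma$ into a positive and a negative part, and consider the corresponding eigenvectors $x=x_++x_-$ with $\|x_+\|=1\geq\|x_-\|$. They form a decreasing family of non-empty weakly compact sets. So some eigenvector for $e^\lambda$ is fixed by all the $N_E$. By Step~2 and Lemma~\ref{unbounded}, $\re\lambda\neq0$.

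The eigenspaces of $A$ for non-unitary characters have dimension at most $r$. For large $E$, the algebra $\mf m^0_E$ has no non-trivial representation of dimension at most $r$, so it acts trivially on them. We can thus choose a non-zero isotropic subspace $V$ which is fixed by all the $N_E$, on which $A$ acts by $e^\lambda$, and which is irreducible under every $\mf m_E$.

\emph{Step 4: the case $p=1$, $\K\neq\HH$.} Here $\mf m_E/\mf m_E^0$ is abelian, so $V$ is a line $\C v$. Since $v$ is cyclic for $\Gamma$, Lemma~\ref{kernel} applies to $\widetilde G_E$ for large $E$. The Gram kernel of the orbit of $v$ is $c\,\Phi$, where $c$ and the parameter do not depend on $E$. Let $n=\dim E-1$ be large. Every space of non-constant harmonics has dimension greater than $r$, so the eigenvalue of $c\,\Phi$ on it is non-positive. We apply Lemma~\ref{eigen}, in which all the gamma factors are now positive.

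In the real case, degree $1$ gives $c>0$ and degree $2$ gives $t\leq1$. In the complex case, we may assume that $a>0$, up to conjugation. The bidegrees $(1,0)$, $(0,1)$, $(1,1)$ and $(2,0)$ give in turn $c>0$, $b\geq0$, $ab\leq0$ and $a\leq1$. So the parameter is $(t,0)$ with $t\leq1$. By (P3), $\sigma$ is the linear lift of $\rho_t$, complexified if $\K=\R$ and possibly conjugated if $\K=\C$.

\emph{Step 5: the case $p\geq2$ or $\K=\HH$.} Theorem~\ref{splitting} applies to $G_E$ and to the projective representation defined by $\sigma$. As $e^\lambda$ is not unitary, $V$ lies in the finite dimensional summand. So $V$ generates an irreducible finite dimensional $\widetilde G_E$-module $F_E$, with highest restricted weight $\lambda=\sum\lambda_i\epsilon_i$, where $\lambda_1\geq\dots\geq\lambda_p\geq0$ and $\lambda_1>0$.

Since $\lambda_1>0$, the space $\g_{-\epsilon_1}V$ is non-zero. The algebra $\mf m_E^0$ acts trivially on $V$, and acts on $\g_{-\epsilon_1}\simeq E\cap E_1^\perp$ without invariant vectors. So it acts non-trivially on $\g_{-\epsilon_1}V$, which lies in the eigenspace of weight $\lambda-\epsilon_1$. By Step~3, $\lambda=\epsilon_1$.

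This determines the highest weight $\Lambda$ of $F_E$. If $\K=\R$, then $\Lambda$ vanishes on $\mf t\subset\mf m^0_E$, so $\Lambda=(1,0,\dots,0)$. If $\K=\HH$, then $\Lambda_1+\Lambda_2=1$, with the same conclusion. If $\K=\C$ and $d=\dim E$, then $\Lambda_1-\Lambda_d=1$ and $\Lambda_2=\Lambda_{d-1}$. So $F_E$ is the standard complex representation $E_\C$ or, when $\K=\C$, possibly its conjugate. The $F_E$ increase with $E$, so the alternative does not depend on $E$, and by Schur's lemma the isomorphisms can be chosen compatibly.

The form on the dense subspace $\bigcup F_E$ is therefore a real multiple of the standard one. The factor is non-zero by density, and positive because the index is finite. By (P3), $\sigma$ is the standard complex representation or its conjugate.

\emph{Step 6: back to $\LL$.} If $\K\neq\C$, then $\sigma$ is of type $\K$. Lemma~\ref{fields} shows that $\pi$ is obtained by extending or restricting scalars, as in the statement. In these cases, and also when $\K=\LL=\C$, $\rho$ agrees on a dense subgroup with one of the listed representations. By continuity, it agrees with it on $G$.

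It remains to exclude $\K=\C\neq\LL$. In that case the complexification of $\pi$ is $\sigma\oplus\ov\sigma$. Fix a small $\theta>0$. For each $E$, choose a unit vector $e\in E^\perp$. Let $g_E$ act by $e^{i\theta}$ on $E$, by $e^{-i\theta\dim E}$ on $e$, and trivially on the orthogonal complement. Lift it to $\Gamma$ along the path given by $\theta$. Then $g_E\to1$ in $G$. On the other hand, $\sigma(g_E)$ is bounded and is eventually equal to $e^{\pm it\theta}$ on each vector of a dense subspace, with $t=1$ for the standard representation. So $\pi(g_E)$ converges strongly to an operator whose complexification is $e^{it\theta}\oplus e^{-it\theta}$. This operator is not $\pm1$, so $\rho(g_E)$ does not converge to $1$, contradicting continuity.
\end{proof}

\end{document}
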